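# The Langlands–Rapoport conjecture for Shimura varieties of abelian type at parahoric level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Langlands–Rapoport conjecture, without the twist present in earlier work, for Shimura data of abelian type whose centre has the same split rank over $\mathbb Q$ and $\mathbb R$. This includes all data of Hodge type. The prime and the parahoric level are arbitrary, and the group need not be quasi-split at $p$. We use the recent proofs of the Tate conjecture for abelian varieties over finite fields and of the algebraicity of specialized Hodge classes. The main new step is a converse to the latter result.

## 1. Introduction

Let $(G,X)$ be a Shimura datum of abelian type, and let $Z$ be the centre of $G$. We assume throughout:

> $(*)$ $Z^\circ$ has the same split rank over $\mathbb Q$ and over $\mathbb R$.

This holds for all data of Hodge type and for all adjoint data.

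Let $p$ be a prime, $\mathbb F=\overline{\mathbb F}_p$, $\mathcal G$ a parahoric model of $G_{\mathbb Q_p}$, and $K_p=\mathcal G(\mathbb Z_p)$. Let $E$ be a $p$-adic completion of the reflex field, with residue field $\mathbb F_{p^r}$. Let $\mathscr S_{K_pK^p}$ be the canonical integral model over $\mathcal O_E$ in the sense of Pappas–Rapoport. It exists in all these cases by [PR1, DHKZ, DY, MW].

**Theorem A.** *For all sufficiently small $K^p$ there are bijections*
$$\mathscr S_{K_pK^p}(\mathbb F)\;\cong\;\coprod_{[\phi]} I_\phi(\mathbb Q)\backslash X_p(\phi)\times X^p(\phi)/K^p ,$$
*compatible with $G(\mathbb A_f^p)$, with $Z(\mathbb Q_p)$ and with Frobenius. Here $[\phi]$ runs over the classes of admissible morphisms, and $I_\phi(\mathbb Q)$ acts by its natural action.*

The notation is recalled in §2. This is the conjecture of Langlands and Rapoport [LR], in the parahoric form of [Ra, Conjecture 9.2]. The proof rests on the following result.

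**Theorem B.** *Let $A$ be an abelian variety over an algebraic closure of $W(\mathbb F)[1/p]$, with good reduction $A_0$. A rational algebraic class of codimension $n$ on $A_0$ is the specialization of an absolute Hodge class on $A$ if and only if its crystalline class lies in $\mathrm{Fil}^nH^{2n}_{\mathrm{dR}}(A)$.*

For divisors this is classical. In general it is a prediction of the $p$-adic variational Hodge conjecture of Fontaine and Messing.

### Previous results

* Kisin [Ki2] treated abelian type at hyperspecial level with $p>2$. In his bijection the action of $I_\phi(\mathbb Q)$ is twisted by an undetermined element of $I_\phi^{\mathrm{ad}}(\mathbb A_f)$. Kisin, Shin and Zhu [KSZ] controlled this twist well enough to count points, but did not remove it.
* Van Hoften [vH] extended Kisin's results to parahoric level under hypotheses that include quasi-splitness at $p$. Gleason, Lim and Xu [GLX] uniformized individual isogeny classes. Shen and Wu [SW] treated the basic locus for abelian type.
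* Langlands–Rapoport [LR] and Milne [Mi5, Mi6] gave conditional approaches based on a good theory of motives. OpenAI has recently proved the Hodge conjecture for CM abelian varieties, and hence the Tate and Hodge standard conjectures for abelian varieties over $\mathbb F$ [O2]. It has also proved that Hodge classes specialize to algebraic classes [O1].

Given [O1, O2], one expects the hyperspecial case to follow from Milne's approach. That approach and Kisin's both match the two sides through special points. This cannot work in general: if $G_{\mathbb Q_p}$ is not quasi-split, an admissible morphism need not come from a special point (see [LR, §6] and [SW]).

**What is new** is Theorem B, together with the resulting proof of Theorem A for every $p$ (including $2$), every parahoric, and every $G_{\mathbb Q_p}$. We take the preprints [O1, O2] as input, only through the statements (M1) and (M2) below. We do not treat data that violate $(*)$.

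### Method

Sections 5 and 6 share some ideas with Dillery's work over function fields [Di], which builds on [LH]. He describes points of a moduli stack as torsors on a global gerbe and allows all inner forms at once. He kills the $H^2$-obstructions to lifting along central extensions. He then tells the resulting pieces apart by a Tate–Nakayama invariant, computed by reduction to induced modules.

Over $\mathbb Q$, we first realize a given torsor on the Shimura variety of *some* inner form of $G$, and then identify that form by its Tate–Nakayama invariant. Dillery kills $H^2$ with the Kaletha gerbe. We use a totally real extension of coefficients instead, because it preserves polarizations. None of his theorems is needed as input.

Totally real extensions go back to Piatetski-Shapiro, Borovoi and Milne, and are used for related purposes in [KZ, O1]. Producing CM lifts from tori goes back to Zink and [LR].

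## 2. Admissible torsors

Let $L=W(\mathbb F)[1/p]$, with Frobenius $\sigma$, and let $\bar L\supset E$ be an algebraic closure. Fix a field isomorphism $\bar L=\mathbb C$ over the reflex field. This singles out places $p$ and $\infty$ of $\overline{\mathbb Q}$. We write $\Gamma_v$ for decomposition groups.

The Hodge filtration of $h:\mathbb S\to G_{\mathbb R}$ is defined by $\mu_h^{-1}$. Thus $H_1$ of an abelian variety has weight $-1$, filtration jumps $-1,0$, and slopes in $[-1,0]$. Let $\mu$ be the conjugacy class of $\mu_h$, and $\mu^\natural\in\pi_1(G)$ its image. Put $V^{a,b}=V^{\otimes a}\otimes V^{\vee\otimes b}$.

A *$G$-torsor on a gerbe* is an exact tensor functor from $\operatorname{Rep}G$ to the representations of the gerbe. Isomorphism classes of torsors are the conjugacy classes of morphisms of Galois gerbes used in [LR].

### The Kottwitz gerbe

The Kottwitz gerbe of $\mathbb Q$ is banded by the protorus with character group $\varinjlim_k\mathbb Z[\mathrm{Pl}_k]_0$. Here $\mathrm{Pl}_k$ is the set of places of a number field $k$, and the subscript means degree zero. Let $B(\mathbb Q,G)$ be the set of classes of $G$-torsors on this gerbe. For a finitely generated Galois module $\Pi$ split by a Galois extension $k$, put
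$$\mathrm{TN}(\Pi)=(\Pi\otimes\mathbb Z[\mathrm{Pl}_k]_0)_{\mathrm{Gal}(k/\mathbb Q)} .$$
We use the following facts from [Ko], for connected reductive $G$.

* **(K1)** There is a functorial map $\kappa_G:B(\mathbb Q,G)\to \mathrm{TN}(\pi_1G)$, which is an isomorphism for tori. Under $\mathrm{TN}(\Pi)\to\bigoplus_v\Pi_{\Gamma_v}$ it gives the local Kottwitz invariants.
* **(K2)** If $G'\to G$ is a $z$-extension, then $B(\mathbb Q,G')\to B(\mathbb Q,G)$ is surjective.
* **(K3)** A class $\mathcal P\in H^1(\mathbb Q,G)$ with $\kappa_G(\mathcal P)=0$ and $\mathcal P_{\mathbb R}$ trivial is trivial.

The twisting bijection $B(\mathbb Q,G^{\mathcal P})\to B(\mathbb Q,G)$ adds $\kappa_G(\mathcal P)$ to the invariant. Indeed, by (K2) this can be checked on the abelianization of a $z$-extension.

### Admissibility

The quasi-motivic gerbe $\mathfrak Q$ (see [Ki2, §3.1]) is the quotient of the Kottwitz gerbe obtained by keeping only the places over $p$ and $\infty$. Let $Q$ be its band. Its representations have three realizations:

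* $\omega^p$, in $\mathbb A_f^p$-modules;
* $\omega_p$, in isocrystals over $\mathbb F$;
* $\omega_\infty$, in graded complex vector spaces with an antilinear operator $j$ such that $j^2=(-1)^n$ in degree $n$.

A real Hodge structure $(V,h)$ gives an object $\xi(V)$ of the last category. It is $V_{\mathbb C}$, graded by minus the weight, with $j(x)=\mu_h(-1)\bar x$. So each $h\in X$ gives a $G$-torsor $\xi_h$.

Put $\alpha(\mu)=\mu^\natural\otimes([\infty]-[p])$. A $G$-torsor $\phi$ on $\mathfrak Q$ is *admissible* if:

* **(A1)** $\omega^p\phi$ is trivial;
* **(A2)** $\omega_\infty\phi\cong\xi_h$ for $h\in X$;
* **(A3)** the class $b$ of $\omega_p\phi$ lies in $B(G,\mu^{-1})$;
* **(A4)** $\kappa_G(\phi)=\alpha(\mu)$.

Let $I_\phi=\underline{\mathrm{Aut}}(\phi)$, and let $X^p(\phi)$ be the set of trivializations of $\omega^p\phi$. Put
$$X_p(\phi)=\{g\in G(L)/\mathcal G(\mathcal O_L):\ g^{-1}b\sigma(g)\in\mathcal G(\mathcal O_L)\,\mathrm{Adm}(\mu^{-1})\,\mathcal G(\mathcal O_L)\},$$
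with Frobenius operator $(b\sigma)^r$. By [He], (A3) is equivalent to $X_p(\phi)\neq\emptyset$.

Condition (A4) is the usual condition on the induced $G/G^{\mathrm{sc}}$-torsor [Ki2, §3.3]. To see this, choose a $z$-extension $G'\to G$ with kernel $Z'$, and a lift $\mu'$ of $\mu$. The usual condition says that $\phi$ lifts to a $G'$-torsor whose abelianization is the standard torsor $\psi_{\mu'}$, which has invariant $\alpha(\mu')$. This implies (A4) by functoriality.

Conversely, assume (A4) and lift $\phi$ using (K2). Since $\mathrm{TN}$ is right exact, we may adjust the lift by $B(\mathbb Q,Z')$ so that its invariant is $\alpha(\mu')$. The adjusted lift comes from $\mathfrak Q$, because its image in $G\times G'^{\mathrm{ab}}$ does and the kernel of the map of bands is connected.

## 3. Reduction of abelian motives

Let $\mathsf{Mot}$ be the Tannakian category of numerical motives generated by abelian varieties over $\mathbb F$. We use two inputs.

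**(M1)** The Tate and Hodge standard conjectures hold for abelian varieties over $\mathbb F$, and homological and numerical equivalence agree ([O2], via [Mi3]). Consequently $\mathsf{Mot}$ is the category of representations of the pseudo-motivic quotient $\mathfrak P$ of $\mathfrak Q$ ([LR, §4], [Mi1], [Mi4, §6]). On every finitely generated subcategory, $\omega^p$ and $\omega_p$ are the étale and crystalline realizations. For a suitable real basis of $\omega_\infty\mathbb Q(1)$, every polarization $\psi$ of an abelian variety is *positive*, meaning that the hermitian form $\psi(x,jy)$ is positive definite.

**(M2)** Let $A/\overline{\mathbb Q}$ be an abelian variety with good reduction $A_0$. The $\ell$-adic and crystalline specializations of a Hodge class on $A$ are the classes of a single rational algebraic cycle on $A_0$ [O1].

Let $P$ be the band of $\mathfrak P$. A character of $P$ consists of an integer $m$ (the weight) and a locally constant $\mathbb Q$-valued function $s$ (the slope) on the $p$-adic places of $\overline{\mathbb Q}$. These satisfy $s+\iota s=m$ for every complex conjugation $\iota$. This description has two consequences.

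* **(P1)** A homomorphism from $P_{\overline{\mathbb Q}}$ lifts uniquely along a central isogeny, provided its weight cocharacter lifts. This is because the characters of weight zero form a $\mathbb Q$-vector space.
* **(P2)** Let $T$ be a $\mathbb Q$-torus that is $\mathbb R$-anisotropic modulo a $\mathbb Q$-split subtorus. Then every homomorphism $Q\to T$ factors through $P$. Indeed, for $\chi\in X^*(T)$ the character $(1+\iota)\chi$ is Galois invariant and independent of $\iota$. A character of $Q$ with this property has constant archimedean part and satisfies $s+\iota s=m$.

We also use some standard facts. Hodge classes on abelian varieties are absolute Hodge (Deligne), and are compatible with the $p$-adic comparison (Blasius–Wintenberger; see [Mo, Theorem 5.6.3]). A rational homomorphism between reductions lifts if and only if it respects the Hodge filtrations. Weak admissibility and Harder–Narasimhan filtrations are compatible with tensor products [Fa].

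### Moving in the period domain

Let $A/\bar L$ be polarized, with good reduction $A_0$, and let $V=H_1(A,\mathbb Q)$. If $D$ is the covariant isocrystal of $A_0$, then $D\otimes_L\bar L=V_{\mathbb C}$. Let $H\subset\mathrm{GSp}(V)$ be a connected reductive group containing the Mumford–Tate group. Let $s$ be the family of $H$-invariant tensors, and let $\mathcal F$ be the $H_{\mathbb C}$-orbit of the Hodge filtration.

A *lift* of $A_0$ is an abelian variety $B/\bar L$ with good reduction, together with a quasi-isogeny $B_0\to A_0$. Call it *compatible* if it carries Hodge tensors with the same $\ell$-adic and crystalline specializations as $s$.

**Lemma 3.1.** *Every lift whose Hodge filtration lies in $\mathcal F$ is compatible. Some compatible lift is defined over $\overline{\mathbb Q}$.*

This is a form of Rapoport–Zink uniformization; compare [GLX] and [O1, §3]. We include a proof.

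*Proof.* Lifts with the same filtration are isogenous, compatibly with their markings. So compatibility depends only on the filtration.

We may assume that the polarization is principal. Let $\mathcal R$ be the generic fibre, over $\mathbb C_p$, of the polarized Rapoport–Zink space of $A_0$. It has an étale period map $\pi$, and an étale map to the Siegel modular variety $\mathcal A$ of some level $n\geq3$ prime to $p$ [RZ]. Put $\mathcal N=\pi^{-1}(\mathcal F)$. This is smooth of dimension $\dim\mathcal F$. Its image $\mathcal F^a\subset\mathcal F$ is the admissible locus for $H$, which is connected by [GL, Theorem 1.1].

Let $z\in\mathcal N(\bar L)$ be compatible. Let $S\to\mathcal A$ be the connected Shimura variety through $z$ defined by its Hodge tensors. It is smooth of dimension $\dim\mathcal F$, and finite over $\mathcal A$. Let $\mathcal Y$ be the connected component of $S\times_{\mathcal A}\mathcal R$ through $z$.

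On $\mathcal Y$ the prime-to-$p$ Tate modules are constant, and the Gauss–Manin connection is the constant connection on $D\otimes\mathcal O$. The tensors coming from $S$ are therefore constant. So every $\bar L$-point of $\mathcal Y$ is compatible.

The filtrations at these points are split by cocharacters of $H$ with weights $-1,0$. Such filtrations form finitely many closed orbits, so $\mathcal Y$ maps to $\mathcal N$. This is a finite map between smooth spaces of the same dimension. Its image is thus the whole connected component of $z$.

Hence in each component of $\mathcal N$, either all $\bar L$-points are compatible or none is. The images of the two kinds of components are open and cover $\mathcal F^a$. They are disjoint, since every nonempty open set has $\bar L$-points. The first kind occurs, so connectedness proves the first assertion.

Finally, $\mathcal Y\to S$ is étale and $S$ is defined over $\overline{\mathbb Q}$. So the image of $\mathcal Y$ contains a $\overline{\mathbb Q}$-point. ∎

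### The reduction functor

Let $\mathsf{AM}$ be the Tannakian category of rational Hodge structures generated by the $H_1(A)$, for $A/\bar L$ with good reduction. It contains all polarizable CM Hodge structures.

Let $\mathsf{FM}$ be the tensor category of pairs $(N,\mathrm{Fil})$, where $N\in\mathsf{Mot}$ and $\mathrm{Fil}$ is a weakly admissible filtration of $\omega_pN\otimes_L\bar L$.

By Lemma 3.1, (M2) holds over $\bar L$. We obtain tensor functors
$$R:\mathsf{AM}\to\mathsf{Mot},\qquad \tilde R:\mathsf{AM}\to\mathsf{FM},$$
with $\omega^pRM=M\otimes\mathbb A_f^p$ and $V_{\mathrm{cris}}(\omega_pRM,\mathrm{Fil})=M\otimes\mathbb Q_p$.

**Lemma 3.2.** *On each finitely generated subcategory of $\mathsf{AM}$ there is a tensor isomorphism $\omega_\infty R\cong\xi$.*

*Proof.* It suffices to treat the category generated by a polarized $V=H_1(A)$. Identify the two functors on $\mathbb Q(1)$ so that the polarization is positive for both. They induce the same grading. They therefore differ by a class in $H^1(\mathbb R,J^1)$, where $J^1$ is a subgroup of the compact symplectic group $U$ of $\xi(V)$.

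By positivity, the class dies in $H^1(\mathbb R,U)$. For a compact group, $H^1$ is the set of conjugacy classes of elements of order at most $2$. So the class is trivial. ∎

**Lemma 3.3.** *Let $(N,\mathrm{Fil})\in\mathsf{FM}$ have weight $-1$ and jumps in $\{-1,0\}$. Suppose it has a positive alternating form $N\otimes N\to\mathbb Q(1)$ respecting filtrations. Then it is $\tilde RH_1(B)$ for a polarized abelian variety $B$.*

*Proof.* Weak admissibility puts the slopes in $[-1,0]$. By Honda–Tate theory, $N$ is $H_1$ of an abelian variety $B_0$. The form differs from a given polarization by a Rosati-symmetric endomorphism with positive eigenvalues. So it is a rational polarization.

By Colmez–Fontaine and [Ki1, Corollary 2.2.6], the filtered isocrystal comes from a $p$-divisible group over the integers of a finite extension of $L$. After changing $B_0$ by an isogeny, Serre–Tate theory gives a formal lift. A multiple of the polarization lifts, so the formal lift is algebraizable. ∎

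## 4. Full faithfulness

Theorem B is the following result, applied to morphisms $\mathbb Q\to H^{2n}(A)(n)$.

**Theorem 4.1.** *The functor $\tilde R:\mathsf{AM}\to\mathsf{FM}$ is fully faithful.*

*Proof.* Faithfulness is clear. Let $V=H_1(A)$, with polarization $\lambda$, and let $(N,\mathrm{Fil})=\tilde RV$. By duality and weights, it suffices to show that every filtered endomorphism $t$ of $N^{\otimes a}$ comes from a Hodge endomorphism of $V^{\otimes a}$.

**Step 1: the group.** For a fibre functor $\omega$ of $\mathsf{Mot}$ over a field, let $H_\omega$ be the identity component of the stabilizer of $t$ in $\mathrm{GSp}(\omega N)$. It contains the scalars and the image of $P$. It is reductive, because for $\omega=\omega_\infty$ it has a real form that is compact modulo scalars.

These groups are compatible with isomorphisms of fibre functors and contain the image of $P$. Descent therefore gives two facts.

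* For each tensor construction $N_1$ on $N$, the algebra $\mathrm{End}_{H_\omega}(\omega N_1)$ is the scalar extension of a $\mathbb Q$-subalgebra of $\mathrm{End}(N_1)$.
* The centralizer of $P$ in $H_\omega$ comes from a $\mathbb Q$-subgroup $I\subset\mathrm{End}(N)^\times$.

Choose a maximal torus $T\subset I$. It is maximal in $H_\omega$ and contains the image of $P$.

From now on, take $\omega=\omega_p\otimes\bar L$ and $H=H_\omega$. The slopes are given by some $\nu\in X_*(T)_{\mathbb Q}^{\Gamma_p}$. Both $t$ and $\lambda$ are morphisms of weakly admissible modules, and exact tensor filtrations split in characteristic zero. So $\mathrm{Fil}$ is split by a cocharacter of $H$. Its conjugates in $X_*(T)$ form a Weyl orbit $\Omega$. For $\beta\in\Omega$, let $\bar\beta$ be its $\Gamma_p$-average.

**Step 2: $\nu$ lies in the convex hull of the $\bar\beta$.** Suppose not. Then there is $\chi\in X^*(T)^{\Gamma_p}$ with $\langle\chi,\nu\rangle<\langle\chi,\beta\rangle$ for all $\beta\in\Omega$.

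The irreducible representation of $H$ with extremal weight $\chi$ occurs in some tensor construction $\omega N_1$. Its isotypic projector lies in $\mathrm{End}(N_1)\otimes\mathbb Q_p$, by Step 1 and the invariance of $\chi$. The projector commutes with Frobenius and preserves the filtration, so its image is weakly admissible.

One slope of this image is $\langle\chi,\nu\rangle$. All its filtration jumps are at least $\min_{\beta\in\Omega}\langle\chi,\beta\rangle$. This contradicts weak admissibility.

We may therefore write
$$m\nu=\bar\beta_1+\dots+\bar\beta_m,\qquad\beta_i\in\Omega .$$

**Step 3: a new filtration on $N\otimes F$.** Let $k_0/\mathbb Q_p$ be a finite Galois extension splitting $T$, with group $\Delta$. Choose $k_1/k_0$ of degree $m$. By Krasner's lemma and weak approximation, there is a totally real field $F$ with $F\otimes\mathbb Q_p=k_1$.

Put $N'=N\otimes F$, with the positive form $\mathrm{Tr}_{F/\mathbb Q}\lambda$. Then $\omega N'=\bigoplus_\tau\omega N$, where $\tau$ runs over the embeddings $F\to\bar L$. Let $H'\subset\prod_\tau H$ and $T'\subset\mathrm{Res}_{F/\mathbb Q}T_F$ be the identity components of the subgroups on which all similitude factors agree. The two facts in Step 1 hold for $H'$ as well.

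Each $\delta\in\Delta$ has $m$ extensions $\tau$ to $k_1$. Assign to these the cocharacters $\beta_1,\dots,\beta_m$. This defines a cocharacter $\beta'$ of $T'$, and hence a filtration $\mathrm{Fil}'$ of $\omega N'$. By construction, $\mathrm{Fil}'$ is conjugate to $\mathrm{Fil}\otimes F$ under $\prod_\tau H^{\mathrm{der}}\subset H'$.

A $\Gamma_p$-invariant character of $\mathrm{Res}_{F/\mathbb Q}T_F$ has the form $\chi'=(\tau|_{k_0}\cdot\chi)_\tau$, with $\chi\in X^*(T)$. For such a character,
$$\langle\chi',\beta'\rangle=\sum_{\delta,i}\langle\delta\chi,\beta_i\rangle=m|\Delta|\langle\chi,\nu\rangle=\langle\chi',\nu\rangle .$$
Apply this to determinants. It shows that the Hodge and Newton degrees agree on every sub-isocrystal stable under $\mathrm{Res}_{F/\mathbb Q}T_F$.

The $\mathbb Q_p$-points of this torus are Zariski dense, and they preserve both Frobenius and $\mathrm{Fil}'$. So the torus preserves the Harder–Narasimhan filtration. It follows that $\mathrm{Fil}'$ is weakly admissible.

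**Step 4: the CM lift.** By Lemma 3.3, $(N',\mathrm{Fil}')=\tilde RV'$ with $V'=H_1(A')$. The action of $T'(\mathbb Q)$ lifts to $A'$, so $T'$ acts on the Hodge structure $V'$.

The cocharacters $\mu_{A'}^{-1}$ and $\beta'$ commute and split the same filtration, so they are equal. Hence the Mumford–Tate group of $A'$ lies in $T'$. For each $n$, the functor $R$ therefore gives an injection
$$\mathrm{End}_{T'}(V'^{\otimes n})\longrightarrow\mathrm{End}_{T'}(N'^{\otimes n}),$$
whose source consists of all $T'$-equivariant linear maps. The $\ell$-adic realization bounds the dimension of the target by that of the source. So the map is bijective.

In particular, every $H'$-invariant endomorphism of $N'^{\otimes n}$ comes from a Hodge endomorphism of $V'^{\otimes n}$. By Step 1 these endomorphisms cut out $H'$, since $H'$ is reductive and contains the scalars. Thus $H'$ descends to a connected reductive $\mathbb Q$-subgroup of $\mathrm{GSp}(V')$ containing the Mumford–Tate group.

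**Step 5: return to $A$.** The abelian variety $A\otimes F$, taken up to isogeny, is a lift of $A'_0$. Its filtration $\mathrm{Fil}\otimes F$ lies in the $H'$-orbit of $\mathrm{Fil}'$. By Lemma 3.1, every $H'$-invariant endomorphism of $N'^{\otimes a}=N^{\otimes a}\otimes F^{\otimes a}$ comes from a Hodge endomorphism of $V^{\otimes a}\otimes F^{\otimes a}$.

Let $e\in F^{\otimes a}$ be the idempotent attached to the multiplication map $F^{\otimes a}\to F$. Then $t\otimes e$ acts by $t$ on the summands indexed by $(\tau,\dots,\tau)$, and by zero on the others. So it is $H'$-invariant, and therefore Hodge. Composing with suitable linear maps $\mathbb Q\to F^{\otimes a}\to\mathbb Q$ shows that $t$ is Hodge. ∎

The essential image of $\tilde R$ is therefore closed under direct summands. It is also closed under sums, tensor products and duals.

## 5. The Tate–Nakayama invariant of a reduction

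For $h:\mathbb S\to G_{\mathbb R}$ with rational weight, let $M_h$ be the associated functor from $\operatorname{Rep}G$ to rational Hodge structures. Call $h$ *good* if $M_h$ takes values in $\mathsf{AM}$. In that case, write $\tilde RM_h=(\phi_h,\mathrm{Fil}_h)$.

**Lemma 5.1.** *Let $h\in X$. There are a datum $(G_1,X_1)$ of Hodge type, a morphism $f:(G_1,X_1)\to(G,X)$, and a point $h_1\in X_1$ with $fh_1=h$, such that:*

1. *$f$ is an isogeny on derived groups;*
2. *$\pi_1(G_1^{\mathrm{der}})$ is a sum of modules induced from $\mathbb Z/2$;*
3. *$h$ is good if and only if the abelian variety $A_{h_1}$ has good reduction.*

*Proof.* By Deligne's classification ([De, §2.3]; see [KP, §4.6]), there is a datum $(G_0,X_0)$ of Hodge type with an isogeny $G_0^{\mathrm{der}}\to G^{\mathrm{der}}$ identifying the adjoint data. It can be chosen so that $G_0^{\mathrm{der}}$ is a product of simply connected groups and of groups of type $D^{\mathbb H}$ with fundamental group $\mathrm{Res}_{k/\mathbb Q}\mu_2$. By real approximation for $G^{\mathrm{ad}}$, we may assume that some $h_0\in X_0$ has $h_0^{\mathrm{ad}}=h^{\mathrm{ad}}$.

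Let $G'\subset G_0\times_{G^{\mathrm{ad}}}G$ be generated by $G_0^{\mathrm{der}}$ and the Mumford–Tate group of $(h_0,h)$. By $(*)$, the torus $G'^{\mathrm{ab}}$ is a quotient of the Serre group. So it is a quotient of the Mumford–Tate group $T_B$ of a CM abelian variety $B$. Put
$$G_1=G'\times_{G'^{\mathrm{ab}}}T_B,\qquad h_1=(h_0,h,h_B).$$

The group $G_1$ is an extension of $T_B$ by $G_0^{\mathrm{der}}$, and it embeds in $G_0\times T_B$. The two similitude characters agree on $h_1$, and hence on $G_1$. So $(G_1,X_1)$ is of Hodge type, and (1) and (2) hold.

For (3), one direction is clear. Suppose that an open subgroup of inertia acts trivially on the $\ell$-adic realization of $M_h$, as it does when $h$ is good. Then the nilpotent monodromy operator of $A_{h_1}$ lies in the Lie algebra of the central subgroup $\ker f$. So it vanishes, and $A_{h_1}$ has good reduction. ∎

**Proposition 5.2.** *Let $G$ be any connected reductive group, and let $M:\operatorname{Rep}G\to\mathsf{AM}$ be an exact tensor functor. Let $\mathcal P$ be its Betti torsor and $\mu$ its Hodge cocharacter. Then*
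$$\kappa_G(RM)=\kappa_G(\mathcal P)+\alpha(\mu).$$

*Proof.* After twisting by $\mathcal P$, we may assume that $M=M_h$. Put $\epsilon(G,h)=\kappa_G(\phi_h)-\alpha(\mu_h)$. This is functorial in $(G,h)$.

All localizations of $\epsilon(G,h)$ vanish. At $\ell\neq p$ this is the étale comparison, and at $\infty$ it follows from Lemma 3.2. At $p$, the torsor $V_{\mathrm{cris}}(\omega_p\phi_h,\mathrm{Fil}_h)$ is trivial, so the local invariant is $-\mu^\natural$ by [Wi].

Suppose first that $h$ is special. By functoriality we may take $G$ to be the Serre torus $S^k$ of a CM field $k$. A locally trivial element of $B(\mathbb Q,S^k)$ is trivial on the band, so it is a locally trivial element of $H^1(\mathbb Q,S^k)$. The sequence
$$1\to\mathrm{Res}_{k^+/\mathbb Q}\mathbb G_m\to\mathrm{Res}_{k/\mathbb Q}\mathbb G_m\times\mathbb G_m\to S^k\to1$$
embeds this group in $\mathrm{Br}(k^+)$. So $\epsilon=0$.

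In general, $M_h$ factors through the Mumford–Tate group of an abelian variety with good reduction. By functoriality and Lemma 5.1, we may assume that $(G,X)$ is of Hodge type and that $\Pi=\pi_1(G^{\mathrm{der}})$ is a sum of modules $\mathrm{Ind}_k^{\mathbb Q}\mathbb Z/2$.

Choose a special point $h_0\in X$. Then $(h,h_0)$ is a good homomorphism into $G''=G\times_{G^{\mathrm{ab}}}G$. The difference of the two projections maps $\pi_1(G'')$ into $\Pi$. So
$$\epsilon(G,h)=\epsilon(G,h)-\epsilon(G,h_0)$$
is the image of a locally trivial element of $\mathrm{TN}(\Pi)$.

For a Galois extension $k'/k$, the decomposition groups generate the Galois group. Hence the coinvariants of $\mathbb Z[\mathrm{Pl}_{k'}]_0$ are $\mathbb Z[\mathrm{Pl}_k]_0$. It follows that $\mathrm{TN}(\mathrm{Ind}_k^{\mathbb Q}\mathbb Z/2)=(\mathbb Z/2)[\mathrm{Pl}_k]_0$, and that localization is the inclusion of this group in $(\mathbb Z/2)[\mathrm{Pl}_k]$. So $\epsilon(G,h)=0$. ∎

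## 6. Every admissible torsor is a reduction

**Theorem 6.1.** *The functor $h\mapsto(\phi_h,\mathrm{Fil}_h)$ is an equivalence between the following groupoids:*

* *the good points of $X$, with morphisms given by $G(\mathbb Q)$;*
* *the pairs $(\phi,\mathrm{Fil})$, where $\phi$ is admissible and $\mathrm{Fil}$ is a weakly admissible filtration of type $\mu^{-1}$ on $\omega_p\phi\otimes\bar L$.*

*Proof.* The torsor $\phi_h$ is admissible by the comparison isomorphisms, Lemma 3.2 and Proposition 5.2. Full faithfulness follows from Theorem 4.1. It remains to show that every pair $(\phi,\mathrm{Fil})$ occurs.

Fix $h\in X$, and let $J=\underline{\mathrm{Aut}}(\xi_h)$. This is the inner form of $G_{\mathbb R}$ with compact adjoint group.

**Step 1: $\phi$ is motivic.** By (A2), $I_{\phi,\mathbb R}$ embeds in $J$. By $(*)$, $J$ is anisotropic modulo the maximal $\mathbb Q$-split torus of $Z$. So (P2) applies to the image of $Q$ in $I_\phi$. Thus $\phi$ takes values in $\mathsf{Mot}$, and $(\phi,\mathrm{Fil})$ takes values in $\mathsf{FM}$.

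**Step 2: the gerbe of lifts.** Choose $f$ and $h_1$ as in Lemma 5.1. Put $G_2=G_1\times Z^\circ$ and $h_2=(h_1,1)$. The map $G_2\to G$ is surjective, and its kernel $C$ is central. The Hodge structures defined by $h_2$ on representations of $G_2^{\mathrm{ab}}$ are of CM type. Their reduction is a $G_2^{\mathrm{ab}}$-torsor $\psi$ on $\mathfrak P$.

The torsors $\phi$ and $\psi$ induce the same homomorphism $P\to G^{\mathrm{ab}}$. Indeed, such a homomorphism is determined by its slope cocharacter, and by (A3) both slope cocharacters are the $\Gamma_p$-average of $-\mu$.

Consider the lifts of $\phi$ to $G_2$, over varying coefficient rings, that induce the same map $P\to G_2^{\mathrm{ab}}$ as $\psi$. The map
$$G_2\to(G\times_{G^{\mathrm{ab}}}G_2^{\mathrm{ab}})^\circ$$
is a central isogeny, and the weight cocharacter lifts to that of $h_2$. By (P1), these lifts form a $C$-gerbe $\mathcal X$ over $\mathbb Q$.

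The lifts of $\xi_h\cong\omega_\infty\phi$ with the grading of $\xi_{h_2}$ form a $C$-gerbe over $\mathbb R$. The functor $\omega_\infty$ maps $\mathcal X_{\mathbb R}$ to it, and a morphism of $C$-gerbes is an equivalence. So there is $x_\infty\in\mathcal X(\mathbb R)$ with $\omega_\infty x_\infty\cong\xi_{h_2}$.

**Step 3: killing the obstruction.** Embed $C$ in an induced torus $U$ such that the class of $\mathcal X$ dies in $H^2(\mathbb Q,U)$. For example, use restriction of scalars from a field that splits both $C$ and $\mathcal X$. Then $\mathcal X=[Y/U]$, where $Y$ is a torsor under the torus $U/C$.

By Hilbert 90, $x_\infty$ lifts to $Y(\mathbb R)$, and the $U(\mathbb R)$-orbit of the lift is open. Since $Y$ is smooth and geometrically connected, Moret-Bailly's theorem [MB] gives a point of $Y$ over a totally real field $F$ all of whose conjugates lie in this orbit.

We obtain a lift $\phi_2$ of $\phi\otimes F$, with values in motives with coefficients in $F$. At every real place of $F$ it satisfies $\omega_\infty\phi_2\cong\xi_{h_2}$.

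**Step 4: the lift comes from an abelian variety.** The groups $G_2$ and $G$ have the same flag varieties. So for each embedding $F\to\bar L$, the filtration $\mathrm{Fil}$ lifts uniquely to one of type $\mu_{h_2}^{-1}$.

The resulting filtration is weakly admissible on representations of $G$, by hypothesis. It is weakly admissible on representations of $G_2^{\mathrm{ab}}$, because there $\phi_2$ and $\psi$ become isomorphic after a finite extension of coefficients. The Harder–Narasimhan filtration is given by a rational cocharacter of $\mathrm{Res}_{F/\mathbb Q}G_{2,F}$, and $G_2\to G\times G_2^{\mathrm{ab}}$ has finite kernel. So this cocharacter is trivial, and $\phi_2$ takes values in $\mathsf{FM}$.

Let $V$ be the symplectic representation of $G_1$, with similitude character $c$. Then $\phi_2(V)$ has weight $-1$ and jumps $-1,0$. Moreover $\phi_2(c)\cong\mathbb Q(1)\otimes F$.

By Step 3, the alternating form on $\phi_2(V)$ is definite at every real place of $F$. Multiply it by an element of $F^\times$ with suitable signs, and take the trace to $\mathbb Q$. The result is positive. By Lemma 3.3, $\phi_2(V)$ lies in the essential image of $\tilde R$.

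Representations of the factor $Z^\circ$ go to trivial objects. Together with $V$ they generate $\operatorname{Rep}G_2$. Tensor products over $F$ are summands of tensor products over $\mathbb Q$, and $\phi(W)$ is a summand of $\phi(W)\otimes F$ for every $W\in\operatorname{Rep}G$. Theorem 4.1 therefore gives an exact tensor functor
$$M:\operatorname{Rep}G\to\mathsf{AM}\qquad\text{with}\qquad\tilde RM\cong(\phi,\mathrm{Fil}).$$

**Step 5: identifying the inner form.** Let $\mathcal P$ be the Betti torsor of $M$. By (A4) and Proposition 5.2, $\kappa_G(\mathcal P)=0$.

By Lemma 3.2 and (A2), there is an isomorphism $\xi M\cong\xi_h$. The Hodge structures of $M$ and $M_h$ then give two homomorphisms $\mathbb S\to J$. Their Hodge cocharacters are conjugate over $\mathbb C$, since $\mathrm{Fil}$ has type $\mu^{-1}$.

All maximal tori of $J$ are conjugate under $J(\mathbb R)$, and their Weyl groups are represented in $J(\mathbb R)$. So the two homomorphisms are conjugate under $J(\mathbb R)$. We may thus choose the isomorphism to commute with $\mathbb S$. It then commutes with complex conjugation, which is $\mu(-1)j$.

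Hence $M_{\mathbb R}\cong M_{h,\mathbb R}$, and in particular $\mathcal P_{\mathbb R}$ is trivial. By (K3), $\mathcal P$ is trivial. Therefore $M\cong M_{h'}$ for some $G(\mathbb R)$-conjugate $h'$ of $h$. ∎

## 7. The special fibre

Let $\mathrm{Sh}_{K_p}$ and $\mathscr S_{K_p}$ denote the limits over $K^p$. We recall the known properties that we need.

**(S1) Moduli** [Mi2, §3]. By $(*)$,
$$\mathrm{Sh}_{K_p}(\mathbb C)=G(\mathbb Q)\backslash X\times G(\mathbb A_f)/K_p.$$
This is the set of classes of triples $(M,\eta^p,\eta_pK_p)$, where $M\cong M_h$ for some $h\in X$, and $\eta^p,\eta_p$ trivialize the étale realizations. Automorphisms of $\mathbb C$ over the reflex field act by conjugating the abelian motives and their trivializations.

**(S2) Local Shimura varieties** ([PR1, §3], [Gl]). For $b\in B(G,\mu^{-1})$, let $\mathcal M(b)$ be the set of $\bar L$-points of the local Shimura variety of level $K_p$. These are the pairs $(\mathrm{Fil},\eta_pK_p)$, where $\mathrm{Fil}$ is weakly admissible of type $\mu^{-1}$ and $\eta_p$ trivializes $V_{\mathrm{cris}}(b,\mathrm{Fil})$. There is a functorial surjective specialization map $\mathrm{sp}$ from $\mathcal M(b)$ to the set $X_p$ of §2. A morphism of data that is an isomorphism on adjoint groups, with corresponding parahorics, induces bijections between the fibres of $\mathrm{sp}$ [PR2, §5.3].

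**(S3) Canonical models** ([PR1, §4], [DHKZ], [DY], [MW]). The models are flat, and the transition maps are finite étale. A point of $\mathrm{Sh}_{K_p}$ over a finite extension of $L$ extends to $\mathscr S_{K_p}$.

The models carry a $\mathcal G$-shtuka. Its fibre at $x\in\mathscr S_{K_p}(\mathbb F)$ is a $G$-isocrystal $b_x$ with a lattice $\Lambda_x$. Let $]x[$ be the set of $\bar L$-points reducing to $x$. For $y\in\,]x[$, the shtuka gives an isomorphism $c_y$ from the $G$-isocrystal of $y$ to $b_x$. On $\bar L$-points, the axiom on formal completions says that
$$]x[\;\longrightarrow\mathrm{sp}^{-1}(\Lambda_x),\qquad y\mapsto c_y(\mathrm{Fil}_y,\eta_{p,y}K_p)\tag{7.1}$$
is a bijection.

The models and their shtukas are unique and functorial in $(G,X,\mathcal G)$. In the Hodge type case, for a suitable symplectic representation $V$, the universal abelian variety extends over the model. On $V$, the map $c_y$ is then the usual identification with the isocrystal of $A_x$.

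A point $y=[h,g]$ has a reduction if and only if $h$ is good. Indeed, by (S1) and (S3), it has a reduction if and only if an open subgroup of inertia acts trivially on the prime-to-$p$ realization of $M_h$. By the proof of Lemma 5.1(3), this is equivalent to $h$ being good. Let $\mathrm{Sh}^{\mathrm{good}}$ be the set of such points, and write $\phi_y=\phi_h$. By flatness, the reduction map
$$\mathrm{red}:\mathrm{Sh}^{\mathrm{good}}\to\mathscr S_{K_p}(\mathbb F)$$
is surjective.

**Lemma 7.1.** *If $y,y'\in\,]x[$, there is an isomorphism $\phi_y\cong\phi_{y'}$ that matches $\eta^p_y$ with $\eta^p_{y'}$ and induces $c_{y'}^{-1}c_y$ on isocrystals.*

*Proof.* Suppose first that $(G,X)$ is of Hodge type. Then $\phi_y(V)=\phi_{y'}(V)=H_1(A_x)$, with the same level structure $\eta^p$. For a $G$-invariant tensor $s$, the classes $\phi_y(s)$ and $\phi_{y'}(s)$ both have étale realization $\eta^p(s)$, so they are equal. The identity of $H_1(A_x)$ therefore extends to an isomorphism $\phi_y\cong\phi_{y'}$. It induces $c_{y'}^{-1}c_y$, because it does so on the faithful representation $V$.

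In general, write $y=[h,g]$. After translating by $g$ and conjugating $\mathcal G$ accordingly, we may assume that $g=1$. Choose $f$ and $h_1$ as in Lemma 5.1, and give $G_1$ the parahoric corresponding to $\mathcal G$.

The point $[h_1,1]$ is good, and it reduces to a point $x_1$ over $x$. By (7.1) and (S2), $f$ maps $]x_1[$ onto $]x[$. So $y'$ also lifts to $]x_1[$, and we push forward the isomorphism from the Hodge type case. ∎

**Proof of Theorem A.** By Theorem 6.1, (S1) and (S2),
$$\mathrm{Sh}^{\mathrm{good}}=\coprod_{[\phi]}I_\phi(\mathbb Q)\backslash\mathcal M(\omega_p\phi)\times X^p(\phi),$$
where $[\phi]$ runs over the admissible classes. Applying $\mathrm{sp}$ gives a surjection
$$\Psi:\mathrm{Sh}^{\mathrm{good}}\longrightarrow\coprod_{[\phi]}I_\phi(\mathbb Q)\backslash X_p(\phi)\times X^p(\phi).$$

The fibre of $\Psi$ through $y=[\phi,z,\eta^p]$ is
$$\{[\phi,z',\eta^p]:\ \mathrm{sp}(z')=\mathrm{sp}(z)\}.$$
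By Lemma 7.1 and (7.1), this is also the fibre of $\mathrm{red}$ through $y$. Since the two surjections have the same fibres, their targets are in bijection. The bijection commutes with $G(\mathbb A_f^p)$ and $Z(\mathbb Q_p)$, because both surjections do.

It remains to check Frobenius. Choose a continuous automorphism $\tau$ of $\bar L$ over $E$ that induces $\sigma^r$ on $L$. Then $\mathrm{red}(\tau y)$ is the $p^r$-Frobenius of $\mathrm{red}(y)$. By (S1) and transport of structure, $\Psi(\tau y)$ is the $\sigma^r$-conjugate of $\Psi(y)=[\phi,\Lambda,\eta^p]$.

Relative Frobenius gives a tensor isomorphism from the identity of $\mathsf{Mot}$ to conjugation by $\sigma^r$. On étale realizations it is the canonical identification. On covariant isocrystals, its inverse is the linearization of $(b\sigma)^r$. Hence
$$\Psi(\tau y)=[\phi,(b\sigma)^r\Lambda,\eta^p].$$

Taking the quotient by $K^p$ completes the proof. ∎
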